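\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\C{{\mathbf{C}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\T{{\mathbf{T}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\M{{\mathcal{M}}}
\newcommand\eps{\varepsilon}

\theoremstyle{plain}
  \newtheorem{theorem}[subsection]{Theorem}
  \newtheorem{proposition}[subsection]{Proposition}
  \newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
  \newtheorem{remark}[subsection]{Remark}
  \newtheorem{example}[subsection]{Example}
\theoremstyle{definition}
  \newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Double ergodic averages on von Neumann algebras]{Norm convergence of double ergodic averages on von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha,\beta$ be automorphisms of a von Neumann algebra $\M$ which preserve a faithful normal state and generate a nilpotent group. We prove that $\frac1N\sum_{n=0}^{N-1}\alpha^n(a)\beta^n(b)$ converges in $L^2$ for all $a,b\in\M$. This was known for abelian $\M$, and for $\beta=\alpha^2$ with $\alpha$ ergodic. Whether ergodicity can be removed is one of two problems that Austin, Eisner and Tao \cite{aet} left open about orders three and four. We also settle the other, by showing that recurrence of order four, or of any higher order, can fail at every positive time in a mixing system. The convergence proof adapts the finitary induction on complexity of Tao \cite{tao}. For traces it bounds the number of fluctuations of the averages polynomially, and for commuting $\alpha,\beta$ it shows that three-point correlations can be modelled by measure-preserving transformations.
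\end{abstract}

\maketitle

\section{Introduction}

A \emph{noncommutative probability space} $(\M,\varphi)$ is a von Neumann algebra $\M$ with a faithful normal state $\varphi$. Its \emph{automorphisms} are the $*$-automorphisms of $\M$ that preserve $\varphi$, and we write $\|x\|_2:=\varphi(x^*x)^{1/2}$. Our main result is the following ergodic theorem. It assumes no ergodicity, and $\varphi$ need not be a trace.

\begin{theorem}[Norm convergence]\label{main}
Let $\alpha,\beta$ be automorphisms of $(\M,\varphi)$ which commute, or more generally generate a nilpotent group. Then for all $a,b\in\M$ the averages
$$\frac1N\sum_{n=0}^{N-1}\alpha^n(a)\beta^n(b)$$
converge in the norm $\|\cdot\|_2$ to an element of $\M$.
\end{theorem}

\begin{remark}
One cannot replace ``nilpotent'' by ``solvable'', even for abelian $\M$ \cite{bl}. Nor can faithfulness be dropped (compare \cite{ekk}). Indeed, let $\M$ consist of all bounded operators on $\C\Omega\oplus\ell^2(\Z)$, with the vector state of $\Omega$, and let $\alpha$ be conjugation by the unitary that fixes $\Omega$ and sends $e_m$ to $e_{m+1}$. If $E\subset\Z$, $ae_m=1_E(m)e_{-m}$ and $b\Omega=e_0$, then $\alpha^n(a)\alpha^{2n}(b)\Omega=1_E(n)e_0$.
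\end{remark}

For abelian $\M$, Theorem \ref{main} is due to Conze and Lesigne \cite{cl} in the commuting case, and to Bergelson and Leibman \cite{bl} in the nilpotent case. These results were extended to any number of factors by Tao \cite{tao} and Walsh \cite{walsh} respectively. For nonabelian $\M$ and powers of a single automorphism, convergence was obtained under additional hypotheses, such as weak mixing or ergodicity, by Niculescu, Str\"oh and Zsid\'o \cite{nsz} and by Fidaleo \cite{fid}.

The closest earlier work is that of Austin, Eisner and Tao \cite{aet}. For a trace $\tau$, an automorphism $\alpha$ of $(\M,\tau)$ and an \emph{order} $k\ge2$, they studied three properties, all of which hold when $\M$ is abelian.
\begin{itemize}
\item[(C)] The averages $\frac1N\sum_{n=0}^{N-1}\alpha^n(a_1)\cdots\alpha^{(k-1)n}(a_{k-1})$ converge in $L^2$ for all $a_1,\dots,a_{k-1}\in\M$.
\item[(R)] For every nonzero $a\ge0$, the Ces\`aro means of the sequence $\operatorname{Re}\tau(a\,\alpha^n(a)\cdots\alpha^{(k-1)n}(a))$ have positive limit inferior.
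\item[(D)] For every nonzero $a\ge0$, this sequence is positive on a set of positive density.
\end{itemize}
All three hold for $k=2$, and for asymptotically abelian systems. For $k=3$ and ergodic $\alpha$, they showed that (C) and (D) hold but (R) can fail, while without ergodicity (D) can fail as well. They also gave ergodic systems violating (C) for $k\ge4$, and violating (D) for odd $k\ge5$. They singled out two open problems: does (C) hold for $k=3$ without ergodicity, and does (D) hold for $k=4$ with ergodicity? We know of no later progress on either. Theorem \ref{main}, with $\beta=\alpha^2$, answers the first affirmatively. The answer to the second is negative.

\begin{theorem}[Failure of recurrence]\label{rec}
For every $k\ge4$ there are a tracial noncommutative probability space $(\M,\tau)$, a mixing automorphism $\alpha$, and an element $a\ge0$ with $\tau(a)=1$, such that
$$\tau\big(a\,\alpha^n(a)\cdots\alpha^{(k-1)n}(a)\big)=-1\qquad\text{for all }n\ge1.$$
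\end{theorem}

Here \emph{mixing} means that $\tau(x\alpha^n(y))\to\tau(x)\tau(y)$ for all $x,y$, which implies ergodicity. Together with \cite{aet}, Theorems \ref{main} and \ref{rec} decide each of (C), (R), (D) at every order, with and without ergodicity.

As in \cite{tao}, convergence will come from a statement about finitely many scales, with bounds that do not depend on the system.

\begin{definition}[Averages]
We write $\E_{n\in I}$ for the average over a finite nonempty set $I$, and put $[N]:=\{0,\dots,N-1\}$ and $A_N(a,b):=\E_{n\in[N]}\alpha^n(a)\beta^n(b)$.
\end{definition}

\begin{theorem}[Finitary norm convergence]\label{main2}
For each $s\ge1$ there is a constant $C_s$ with the following property. Let $\varphi$ be a trace, let $\alpha,\beta$ generate a nilpotent group of step at most $s$, let $\|a\|,\|b\|\le1$, and let $0<\eps\le1$. If $N_1<N_1'\le N_2<N_2'\le\dots\le N_R<N_R'$ are positive integers with
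$$\|A_{N_j}(a,b)-A_{N_j'}(a,b)\|_2\ge\eps\qquad(1\le j\le R),$$
then $R\le C_s\,\eps^{-2^{s+2}-2}$.
\end{theorem}

\begin{remark}
In particular the averages are uniformly metastable in the sense of \cite{tao}. Given a function $F$ with $F(L)\ge L$, put $L_1:=1$ and $L_{i+1}:=F(L_i)$. Then the averages oscillate by less than $\eps$ on one of the first $O_{s,\eps}(1)$ intervals $[L_i,F(L_i)]$. The theorem already has content for matrix algebras, because the bound does not involve the dimension. We make no claim that the exponent is sharp. For abelian $\M$ and $s=1$, the optimal bound $O(\eps^{-2})$ is proved in \cite{dkst}.
\end{remark}

The method also describes the individual correlations. Call a sequence $u(n)$, $n\ge0$, \emph{classical} if
$$u(n)=\int_X f_0\cdot(f_1\circ T_1^n)\cdot(f_2\circ T_2^n)\,dP$$
for commuting invertible measure-preserving transformations $T_1,T_2$ of a probability space $(X,P)$ and bounded functions $f_0,f_1,f_2$. Call $u$ \emph{null} if $\E_{n\in I}|u(n)|\to0$ as the length of the interval $I\subset[0,\infty)$ tends to infinity.

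\begin{theorem}[Commutative models]\label{model}
Let $\alpha,\beta$ be commuting automorphisms of $(\M,\varphi)$, let $a_0,a,b\in\M$, and let $\eps>0$. Then
$$\varphi\big(a_0\,\alpha^n(a)\,\beta^n(b)\big)=u_1(n)+u_2(n)+u_3(n)\qquad(n\ge0),$$
where $u_1$ is classical, $u_2$ is null, and $\sup_n|u_3(n)|\le\eps$.
\end{theorem}

\begin{remark}
Frantzikinakis \cite[Theorem 1.1]{fr} showed that for every classical $u$ and every $\eps>0$ there is a $2$-step nilsequence $\psi$ with $\limsup_{|I|\to\infty}\E_{n\in I}|u(n)-\psi(n)|^2\le\eps$. By Theorem \ref{model}, the same holds for noncommutative three-point correlations.
\end{remark}

The linearity of the iterates is essential: Walsh's theorem on polynomial iterates has no analogue here, even with two factors.

\begin{proposition}[Polynomial iterates]\label{poly}
For every set $E$ of positive integers there are commuting automorphisms $\alpha,\beta$ of a tracial space $(\M,\tau)$, and unitaries $x,y,z\in\M$, such that $\tau\big(x\cdot\alpha^n\beta^{n^2}(y)\cdot\alpha^{2n}\beta^{2n^2}(z)\big)=1_E(n)$ for all $n\ge1$.
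\end{proposition}

The idea that we take from \cite{tao} is that an obstruction to convergence at a long scale produces an \emph{anti-uniform} function, and that at much shorter scales such a function is an average of objects of lower complexity. We use it in the form given by Walsh \cite{walsh}, and by Zorin-Kranich \cite{zk} for amenable groups, where the drop in complexity comes from shifting the variable of the long average. Our observation is that, with two factors, this step never moves one element of $\M$ past another. The element used to test the long average ends up on the far right, where it acts as an operator in the commutant, and what remains is again a product of two factors. With three or more factors the product gets longer instead, in agreement with the counterexamples.

The $\sigma$-algebras that \cite{tao} builds from anti-uniform functions are not available to us, since they require products of such functions to have low complexity. Walsh avoids them by means of the Hahn--Banach theorem. We show instead that anti-uniform vectors from different scales are almost orthogonal, which also gives the polynomial bound. Theorem \ref{model} comes from weak limits of the same vectors. A related use of Walsh's ideas, for measure-preserving systems, appears in recent work of Andreevski and Hern\'andez \cite{ah}.

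For Theorem \ref{rec} we follow \cite{aet} in imposing group relations along arithmetic progressions. The new ingredients are abelian subgroups that carry Riesz products, and the use of nonpositive curvature to exclude unwanted relations. We do not address almost uniform convergence, the noncommutative counterpart of pointwise convergence.

\subsection{Organisation}
Section \ref{notation-sec} sets up the Hilbert space framework and defines complexity. In Section \ref{gen-sec} we derive Theorems \ref{main} and \ref{main2} from an inequality for actions of arbitrary groups, Theorem \ref{main3}. That inequality is proved by induction on complexity in Sections \ref{base-sec} and \ref{ind-sec}. Theorem \ref{model} is proved in Section \ref{model-sec}, and Theorem \ref{rec} in Section \ref{rec-sec}. The appendix contains the geometric input for the latter, together with the proof of Proposition \ref{poly}.

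\section{Notation}\label{notation-sec}

\subsection{The standard representation}
We let $\M$ act on the GNS space $H$ of $\varphi$, whose inner product is linear in the first variable. The unit vector $\Omega$ representing $\varphi$ is cyclic and separating both for $\M$ and for its commutant $\M'$, and $\|x\|_2=\|x\Omega\|$. An automorphism $\gamma$ defines a unitary $U_\gamma$ by $U_\gamma x\Omega:=\gamma(x)\Omega$. The map $\gamma\mapsto U_\gamma$ is a homomorphism, $U_\gamma\Omega=\Omega$, and $U_\gamma xU_\gamma^{-1}=\gamma(x)$ for $x\in\M$. Hence conjugation by $U_\gamma$ also preserves $\M'$.

\begin{definition}[Right bounded elements]
An element $x\in\M$ is \emph{right bounded} if $x\Omega=x'\Omega$ for some, necessarily unique, $x'\in\M'$.
\end{definition}

The right bounded elements form an algebra invariant under all automorphisms, with
\begin{equation}\label{prime}
(xy)'=y'x',\qquad \gamma(x)'=U_\gamma x'U_\gamma^{-1}.
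\end{equation}
If $\varphi$ is a trace, every $x$ is right bounded: $x'$ is right multiplication by $x$, and $\|x'\|=\|x\|$. In general, the right bounded elements are $\|\cdot\|_2$-dense in $\M$. This is the only fact we need from Tomita--Takesaki theory \cite[Chapter VIII]{tak}. The entire analytic elements of the modular group $\sigma^\varphi$ are dense, and for these one has $x'=J_\varphi\,\sigma^\varphi_{-i/2}(x^*)J_\varphi$, where $J_\varphi$ is the modular conjugation. For $x,y\in\M$ we have
\begin{equation}\label{holder}
\|xy\|_2\le\|x\|\,\|y\|_2,\qquad\text{and}\qquad\|xy\|_2\le\|y'\|\,\|x\|_2\ \text{ if $y$ is right bounded.}
\end{equation}

\begin{definition}[Weak norm]
For $x\in\M$ we set
$$\|x\|_*:=\sup\{|\langle x\Omega,c\Omega\rangle|:\ c\in\M',\ \|c\|\le1\}.$$
\end{definition}

For a trace this is the $L^1$ norm. The supremum is attained, since the unit ball of $\M'$ is weakly compact. Clearly $\|x\|_*\le\|x\|_2$, and taking $c$ proportional to $x'$ gives
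\begin{equation}\label{interp}
\|x\|_2^2\le\|x'\|\,\|x\|_*\qquad\text{for right bounded }x.
\end{equation}

\subsection{Complexity}
From now on $G$ is a discrete group, and an \emph{action} is a homomorphism $g\mapsto\alpha_g$ from $G$ to the automorphisms of $(\M,\varphi)$. We identify an automorphism with the action of $\Z$ that it generates.

\begin{definition}[Complexity]\label{complex}
Given actions $\alpha,\beta$ and $h\in G$, put $\theta_h:=\beta_h^{-1}\alpha_h$, and define a new action $\beta^{(h)}$ by
$$\beta^{(h)}_g:=\theta_h\,\alpha_g\,\theta_h^{-1}.$$
The pair $(\alpha,\beta)$ has \emph{complexity at most $0$} if $\beta=\alpha$. For $d\ge1$, it has \emph{complexity at most $d$} if $(\alpha,\beta^{(h)})$ has complexity at most $d-1$ for every $h\in G$.
\end{definition}

\begin{example}\label{ex-comm}
Let $\beta_g=\alpha_g\gamma_g$, where $\gamma$ is an action commuting with $\alpha$. Then $\theta_h=\gamma_h^{-1}$, so $\beta^{(h)}=\alpha$ and the complexity is at most $1$. This covers two commuting automorphisms.
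\end{example}

\begin{example}\label{ex-nil}
Suppose that $\alpha,\beta$ take values in a nilpotent group $K$ with lower central series $K=K_1\supset\dots\supset K_{s+1}=\{1\}$. If $\beta_g\equiv\alpha_g$ modulo $K_i$ for all $g$, then $\theta_h\in K_i$, and so $\beta_g^{(h)}\equiv\alpha_g$ modulo $K_{i+1}$ for all $g,h$. By downward induction on $i$, such a pair has complexity at most $s+1-i$. Taking $i=1$ shows that $(\alpha,\beta)$ has complexity at most $s$.
\end{example}

\section{A generalisation of Theorem \ref{main}}\label{gen-sec}

For a finitely supported function $\mu:G\to\R$, write
$$A^{\alpha,\beta}_\mu(a,b):=\sum_{g\in G}\mu(g)\,\alpha_g(a)\beta_g(b).$$
We will take $\mu$ to be half the difference of two uniform distributions.

\begin{definition}[Separated weights]
A \emph{weight} is a finitely supported function $\mu:G\to\R$ with $\sum_g\mu(g)=0$ and $\sum_g|\mu(g)|\le1$. Weights $\mu_1,\dots,\mu_J$ are \emph{$\eta$-separated} if
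\begin{equation}\label{sep}
\sum_{h\in G}|\mu_j(hg)-\mu_j(h)|\le\eta\qquad\text{whenever }i<j\text{ and }\mu_i(g)\ne0.
\end{equation}
\end{definition}

\begin{theorem}[Cancellation between scales]\label{main3}
Let $(\alpha,\beta)$ have complexity at most $d$, let $\|a\|,\|b\|\le1$, and let $\mu_1,\dots,\mu_J$ be $\eta$-separated weights. Then
$$\frac1J\sum_{j=1}^J\big\|A^{\alpha,\beta}_{\mu_j}(a,b)\big\|_*\le3\Big(\frac1J+\eta\Big)^{2^{-d-1}}.$$
\end{theorem}

Assume this theorem for the rest of the section. Suppose also that $a,b$ are right bounded, with $\|a'\|,\|b'\|\le1$. By \eqref{prime}, each $A^{\alpha,\beta}_{\mu_j}(a,b)$ is right bounded, and the associated element of $\M'$ has norm at most $1$. So \eqref{interp} gives
\begin{equation}\label{l2}
\frac1J\sum_{j=1}^J\big\|A^{\alpha,\beta}_{\mu_j}(a,b)\big\|_2^2\le3\Big(\frac1J+\eta\Big)^{2^{-d-1}}.
\end{equation}

In view of Example \ref{ex-nil}, the next result contains Theorem \ref{main}. By Example \ref{ex-comm}, it also extends the convergence theorem of Bergelson, McCutcheon and Zhang \cite{bmz} for two commuting actions of an amenable group.

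\begin{theorem}[Norm convergence for amenable groups]\label{amen}
Let $\Phi_1,\Phi_2,\dots$ be finite nonempty subsets of $G$ with $|\Phi_Ng\,\triangle\,\Phi_N|/|\Phi_N|\to0$ for every $g\in G$. If $(\alpha,\beta)$ has finite complexity, then for all $a,b\in\M$ the averages $\E_{g\in\Phi_N}\alpha_g(a)\beta_g(b)$ converge in $\|\cdot\|_2$ to an element of $\M$. The limit does not depend on the sequence $(\Phi_N)$.
\end{theorem}

\begin{proof}
Let $\nu_N$ be the uniform distribution on $\Phi_N$. Suppose first that $a,b$ are right bounded, and rescale them so that $a,a',b,b'$ have norm at most $1$. If the averages are not Cauchy, there is $\eps>0$ such that
$$\|A_\mu^{\alpha,\beta}(a,b)\|_2\ge\eps,\qquad\mu=\tfrac12(\nu_N-\nu_{N'}),$$
for pairs $N,N'$ with $\min(N,N')$ arbitrarily large. Given $J$ and $\eta>0$, we may choose $J$ such weights one after another so that \eqref{sep} holds, since at each stage only finitely many $g$ are involved. For large $J$ and small $\eta$ this contradicts \eqref{l2}.

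Now let $a,b$ be arbitrary, and let $\eps>0$. Choose a right bounded $b_1$ with $\|a\|\,\|b-b_1\|_2\le\eps$, and then a right bounded $a_1$ with $\|b_1'\|\,\|a-a_1\|_2\le\eps$. By \eqref{prime} and \eqref{holder},
$$\|\alpha_g(a)\beta_g(b)-\alpha_g(a_1)\beta_g(b_1)\|_2\le2\eps\qquad\text{for all }g.$$
Hence the averages for $a,b$ are Cauchy too. They are bounded in operator norm, so they have a weak operator cluster point in $\M$, and this must be their $\|\cdot\|_2$-limit. The last assertion follows by interleaving two sequences $(\Phi_N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\nu_N$ be the uniform distribution on $[N]$, and put $\mu_j:=\frac12(\nu_{N_j}-\nu_{N_j'})$. Since $\|\nu_N-\nu_{N'}\|_{\ell^1}=2(1-N/N')$ for $N<N'$, the hypothesis forces $N_j\le(1-\eps/2)N_j'$. Therefore $N_i'\le(1-\eps/2)^{j-i-1}N_j$ for $i<j$.

Put $\eta:=\frac12(\eps^2/12)^{2^{s+1}}$, and choose an integer $r=O_s(\eps^{-2})$ with $(1-\eps/2)^{r-1}\le\eta/2$. For $0\le g<N_i'$, the left side of \eqref{sep} is at most $2N_i'/N_j$. So the $J:=\lceil R/r\rceil$ weights $\mu_1,\mu_{1+r},\mu_{1+2r},\dots$ are $\eta$-separated.

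As $\varphi$ is a trace, \eqref{l2} applies with $d=s$. It gives $\eps^2/4\le3(1/J+\eta)^{2^{-s-1}}$, that is, $1/J+\eta\ge2\eta$. Thus $R\le rJ\le r/\eta$, which is the required bound.
\end{proof}

\section{The base case}\label{base-sec}

When $d=0$ we have $\beta=\alpha$, and Theorem \ref{main3} is a finitary form of the mean ergodic theorem. Write $U_g:=U_{\alpha_g}$, $S_j:=\sum_g\mu_j(g)U_g$ and $\xi:=ab\Omega$. Then $A^{\alpha,\alpha}_{\mu_j}(a,b)\Omega=S_j\xi$, with $\|S_j\|\le1$ and $\|\xi\|\le1$.

For $i<j$, the identity $\sum_g\mu_i(g)=0$ gives
$$S_jS_i^*=\sum_{g,h}\mu_i(g)\mu_j(h)U_{hg^{-1}}=\sum_{g,h}\mu_i(g)\big(\mu_j(hg)-\mu_j(h)\big)U_h.$$
So $\|S_jS_i^*\|\le\eta$ by \eqref{sep}. Choose unit vectors $\zeta_j$ with $\langle S_j\xi,\zeta_j\rangle=\|S_j\xi\|$. By the Cauchy--Schwarz inequality,
$$\Big(\sum_{j}\|S_j\xi\|\Big)^2\le\Big\|\sum_jS_j^*\zeta_j\Big\|^2\le J+2\sum_{i<j}\|S_jS_i^*\|\le J+J^2\eta.$$
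Since $\|\cdot\|_*\le\|\cdot\|_2$, this proves the case $d=0$.

\section{The inductive case}\label{ind-sec}

It may help to see the main step first for a trace and two commuting automorphisms. Pairing $A_{N'}(a,b)$ with an element $c$ of $\M$ is the same as pairing $b$ with
$$D:=\E_{m\in[N']}\beta^{-m}\big(\alpha^m(a^*)\,c\big).$$
If $n$ is much smaller than $N'$, we may replace $m$ by $m+n$ in this average, and we obtain
$$\alpha^n(a)\beta^n(D)\approx\E_{m\in[N']}\ \alpha^n\big(a\cdot\beta^{-m}\alpha^m(a^*)\big)\cdot\beta^{-m}(c).$$
The two factors that depend on $n$ are adjacent, and they merge into one. So the short averages of the pair $(a,D)$ are averages over $m$ of ordinary ergodic averages, multiplied on the right by elements independent of $n$. The base case controls these.

For the general argument, fix actions $\alpha,\beta$ and an element $a$ with $\|a\|\le1$. Write $V_g:=U_{\beta_g}$.

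\begin{definition}[Anti-uniform vectors]
For finitely supported $w:G\to\C$ and $c\in\M'$, set
$$D(w,c):=\sum_{h\in G}w(h)\,V_h^{-1}\alpha_h(a^*)\,c\,\Omega.$$
\end{definition}

We have $\|D(w,c)\|\le\|w\|_{\ell^1}\|c\|$, and for all $\xi\in H$,
\begin{equation}\label{dual}
\langle\xi,D(w,c)\rangle=\sum_{g\in G}\overline{w(g)}\,\langle\alpha_g(a)V_g\xi,c\Omega\rangle.
\end{equation}

\begin{lemma}[Anti-uniform vectors lower the complexity]\label{lower}
Put $b_h:=\theta_h(a^*)\in\M$ and $c^{(h)}:=V_h^{-1}cV_h\in\M'$. Then for every $g\in G$,
$$\alpha_g(a)V_gD(w,c)=\sum_{h\in G}w(hg)\;c^{(h)}\,\alpha_g(a)\,\beta^{(h)}_g(b_h)\,\Omega.$$
\end{lemma}

\begin{proof}
Replacing $h$ by $hg$ in the definition of $D(w,c)$, we get
$$V_gD(w,c)=\sum_hw(hg)\,V_h^{-1}\,\alpha_h\alpha_g(a^*)\,c\,\Omega.$$
For $x\in\M$ we have $V_h^{-1}xc\Omega=\beta_h^{-1}(x)\,c^{(h)}\Omega$, because $V_h\Omega=\Omega$. Also
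$$\beta_h^{-1}\alpha_h\alpha_g(a^*)=\theta_h\alpha_g(a^*)=\beta_g^{(h)}(b_h).$$
Now apply $\alpha_g(a)$, and move $c^{(h)}\in\M'$ to the left.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $d\ge1$, and assume the theorem for $d-1$. Put $\delta:=1/J+\eta$. We may assume that $\delta\le1$, since otherwise the claim is trivial.

Choose $c_j\in\M'$ with $\|c_j\|\le1$ and $\langle A^{\alpha,\beta}_{\mu_j}(a,b)\Omega,c_j\Omega\rangle=\|A^{\alpha,\beta}_{\mu_j}(a,b)\|_*$, and let $D_j:=D(\mu_j,c_j)$. By \eqref{dual},
\begin{equation}\label{cs}
\sum_j\big\|A^{\alpha,\beta}_{\mu_j}(a,b)\big\|_*=\Big\langle b\Omega,\sum_jD_j\Big\rangle\le\Big\|\sum_jD_j\Big\|.
\end{equation}
We claim that the $D_j$ are almost orthogonal on average. For $i<j$, \eqref{dual} and Lemma \ref{lower} give
$$\langle D_j,D_i\rangle=\sum_{g,h}\mu_i(g)\,\mu_j(hg)\,\big\langle\alpha_g(a)\beta_g^{(h)}(b_h)\Omega,\ (c_j^{(h)})^*c_i\Omega\big\rangle.$$
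The inner products on the right have modulus at most $1$. So by \eqref{sep} we may replace $\mu_j(hg)$ by $\mu_j(h)$, with an error of at most $\eta$. The operator $(c_j^{(h)})^*c_i$ lies in the unit ball of $\M'$ and does not depend on $g$. Summing over $g$ first, we find that
$$|\langle D_j,D_i\rangle|\le\eta+\sum_h|\mu_j(h)|\ \big\|A_{\mu_i}^{\alpha,\beta^{(h)}}(a,b_h)\big\|_*.$$
For each $h$, the pair $(\alpha,\beta^{(h)})$ has complexity at most $d-1$, and $\|b_h\|\le1$. Neither $\beta^{(h)}$ nor $b_h$ depends on $i$. The induction hypothesis therefore gives
$$\sum_{i=1}^J\big\|A_{\mu_i}^{\alpha,\beta^{(h)}}(a,b_h)\big\|_*\le3J\delta^{2^{-d}},$$
and hence $\sum_{i<j}|\langle D_j,D_i\rangle|\le(j-1)\eta+3J\delta^{2^{-d}}$ for each $j$. As $\|D_j\|\le1$, it follows that
$$\Big\|\sum_jD_j\Big\|^2\le J+J^2\eta+6J^2\delta^{2^{-d}}\le7J^2\delta^{2^{-d}}.$$
Inserting this into \eqref{cs} closes the induction. Theorems \ref{main}, \ref{main2} and \ref{amen} are now proved.
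\end{proof}

\section{A correspondence principle}\label{model-sec}

We now prove Theorem \ref{model}. Write $\T:=\R/\Z$ and $e(t):=e^{2\pi it}$, and let $B$ be the closed unit disc in $\C$. The classical sequences form a vector space, as one sees by taking disjoint unions of systems. The following variant of the Furstenberg correspondence principle supplies the examples we need.

\begin{lemma}[Building a classical system]\label{corr}
Let $I_j\subset\Z$ be intervals with $|I_j|\to\infty$, let $w_j:\Z\to B$, and let $\rho_m$ \textup{(}$m\in\Z$\textup{)} be complex measures on $\T$ of total variation at most $1$. If the limit
$$u(n):=\lim_{j\to\infty}\E_{m\in I_j}w_j(m+n)\int_\T e(nt)\,d\rho_m(t)$$
exists for every $n\ge0$, then $u$ is classical.
\end{lemma}

\begin{proof}
Let $X:=(B\times B\times\T\times\T)^\Z$, with coordinates $(z_m,r_m,t_m,y_m)_{m\in\Z}$. Let $T_1$ replace every $y_m$ by $y_m+t_m$, and let $T_2$ be the left shift. These are commuting homeomorphisms of a compact metrisable space.

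Write each $\rho_m$ as a probability measure times a $B$-valued density. This gives a probability law for the pair $(r_m,t_m)$ under which $r_me(nt_m)$ has mean $\int e(nt)\,d\rho_m(t)$ for all $n$. Let $P_j$ be the product measure on $X$ under which $z_m=w_j(m)$, the pairs $(r_m,t_m)$ have these laws, and the $y_m$ are uniform. Each $P_j$ is $T_1$-invariant. Hence any weak-$*$ limit point $P$ of the measures $\E_{m\in I_j}(T_2^m)_*P_j$ is invariant under both $T_1$ and $T_2$.

Take $f_0:=r_0e(-y_0)$, $f_1:=e(y_0)$ and $f_2:=z_0$. Then $f_0\cdot(f_1\circ T_1^n)\cdot(f_2\circ T_2^n)$ is the continuous function $r_0e(nt_0)z_n$. Its integral against $(T_2^m)_*P_j$ is $w_j(m+n)\int e(nt)\,d\rho_m(t)$, so its integral against $P$ is $u(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Write $U:=U_\alpha$ and $V:=U_\beta$. The sequence in question is $\langle\alpha^n(a)V^nb\Omega,a_0^*\Omega\rangle$. Since $\M'\Omega$ is dense, we may replace $a_0^*\Omega$ by $c\Omega$ for some $c\in\M'$, at the cost of a uniformly small error. After rescaling, we may assume that $\|a\|,\|c\|\le1$. For $\xi\in H$ put
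$$u_\xi(n):=\langle\alpha^n(a)V^n\xi,c\Omega\rangle.$$
This is linear in $\xi$, and $|u_\xi(n)|\le\|\xi\|$.

Let $\mathcal D\subset H$ be the set of weak limits of sequences $D(w_j/|I_j|,c)$, where $I_j\subset[0,\infty)$ are intervals with $|I_j|\to\infty$, and $w_j:\Z\to B$ is supported in $I_j$.

\emph{If $\xi$ is orthogonal to $\mathcal D$, then $u_\xi$ is null.} Otherwise there are such intervals on which $\E_{m\in I_j}|u_\xi(m)|$ stays bounded away from zero. By \eqref{dual}, this average equals $\langle\xi,D(w_j/|I_j|,c)\rangle$ for a suitable $w_j$. Passing to a weakly convergent subsequence gives an element of $\mathcal D$ that is not orthogonal to $\xi$.

\emph{If $\xi\in\mathcal D$, then $u_\xi$ is classical.} Since $\alpha$ and $\beta$ commute, $\beta^{(m)}=\alpha$. So Lemma \ref{lower} gives, for fixed $n$,
$$u_{D(w_j/|I_j|,c)}(n)=\E_{m\in I_j}w_j(m+n)\,\big\langle U^n(ab_m\Omega),(c^{(m)})^*c\Omega\big\rangle+O(n/|I_j|).$$
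The vectors $ab_m\Omega$ and $(c^{(m)})^*c\Omega$ have norm at most $1$. By the spectral theorem, the inner product therefore equals $\int e(nt)\,d\rho_m(t)$ for a measure $\rho_m$ of total variation at most $1$. Now let $j\to\infty$ and apply Lemma \ref{corr}.

Finally, write $b\Omega=\xi_1+\xi_2+\xi_3$, where $\xi_1$ is a finite linear combination of elements of $\mathcal D$, $\xi_2$ is orthogonal to $\mathcal D$, and $\|\xi_3\|$ is as small as we please. This gives the required decomposition.
\end{proof}

\section{Failure of recurrence}\label{rec-sec}

Fix $k\ge4$, and put $L:=2^{k+1}$. Let $\Gamma$ be the group with generators
$$x_{l,j,t}\qquad(1\le l\le L,\quad0\le j\le k-1,\quad t\in\Z)$$
and the following relations. Generators with the same index $t$ commute, and
\begin{equation}\label{relator}
x_{l,0,t}\;x_{l,1,t+n}\cdots x_{l,k-1,t+(k-1)n}=1\qquad\text{for all }l,\ t\text{ and }n\ge1.
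\end{equation}
Let $\Lambda_t$ be the subgroup generated by the $kL$ generators with index $t$. Let $\sigma$ be the automorphism of $\Gamma$ that increases every index $t$ by $1$. The following lemma is proved in the appendix.

\begin{lemma}[No unexpected relations]\label{group}\
\begin{itemize}
\item[(i)] Each $\Lambda_t$ is free abelian on its $kL$ generators.
\item[(ii)] Let $n\ge1$, and suppose that $g_0\cdots g_{k-1}=1$ with $g_j\in\Lambda_{jn}$. Then either all the $g_j$ are trivial, or there is an $l$ such that each $g_j$ is a positive power of $x_{l,j,jn}$.
\item[(iii)] No nonzero power of $\sigma$ fixes a nontrivial element of $\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{rec}]
Let $\M$ be the group von Neumann algebra of $\Gamma$, with its canonical trace $\tau(g)=1_{g=1}$, and let $\alpha$ be induced by $\sigma$. If $g,h\in\Gamma$ and $h\ne1$, then by (iii) we have $g\sigma^n(h)=1$ for at most one $n$. Since the group ring is dense in $L^2$, it follows that $\alpha$ is mixing.

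Put $\kappa_0:=-1$ and $\kappa_j:=1$ for $1\le j\le k-1$, and form the Riesz product
$$a:=\prod_{l=1}^L\prod_{j=0}^{k-1}\Big(1+\kappa_j\,\frac{x_{l,j,0}+x_{l,j,0}^{-1}}2\Big)=\sum_{g\in\Lambda_0}\hat a(g)\,g.$$
The factors commute and are nonnegative, so $a\ge0$. By (i),
$$\tau(a)=\hat a(1)=1,\qquad\hat a(x_{l,j,0})=\kappa_j/2,\qquad\hat a(x_{l,j,0}^p)=0\quad(p\ge2).$$

Now expand $\tau(a\,\alpha^n(a)\cdots\alpha^{(k-1)n}(a))$ as a sum over the solutions of $g_0\cdots g_{k-1}=1$ with $g_j\in\Lambda_{jn}$. By (ii), only the trivial solution and the $L$ relations \eqref{relator} with $t=0$ contribute. The former contributes $1$, and each of the latter contributes $-2^{-k}$. The total is $1-2^{-k}L=-1$.
\end{proof}

\appendix

\section{Short relations and nonpositive curvature}

We use the following standard facts from \cite[Chapters I.1, I.7, II.1, II.4 and II.5]{bh}. All complexes are assumed to have finitely many isometry types of cells. They need not be locally finite.

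\begin{itemize}
\item[(F1)] If the vertex links of a connected piecewise Euclidean complex are CAT(1), then its universal cover is CAT(0). The angle between two geodesics issuing from a vertex is the minimum of $\pi$ and the distance between their directions in the link.
\item[(F2)] A piecewise spherical complex is CAT(1) if its vertex links are CAT(1) and it contains no isometrically embedded circle of length less than $2\pi$. In particular, a metric graph with no cycle shorter than $2\pi$ is CAT(1).
\item[(F3)] In a CAT(0) space, local geodesics are geodesics, and two points are joined by a unique geodesic. Angles satisfy the triangle inequality, and the angles of a triangle sum to at most $\pi$.
\end{itemize}

By triangulating from one vertex, we see from (F3) that a geodesic polygon with $m\ge3$ distinct vertices has angle sum at most $(m-2)\pi$.

In a complex with a single vertex $o$, an oriented edge $x$ determines two points of the link. We denote the initial direction of $x$ by $x^+$, and that of $x^{-1}$ by $x^-$. A corner of a $2$-cell between consecutive letters $x,y$ of its boundary word gives an arc in the link from $x^-$ to $y^+$.

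\begin{proof}[Proof of Lemma \ref{group}]
For each $t\in\Z$ take a flat torus $(\R/\Z)^{kL}$, and label its coordinate circles by the generators with index $t$. Identify the origins of all these tori to one vertex $o$. For each relation \eqref{relator}, attach a regular Euclidean $k$-gon with unit sides along the corresponding loop. The resulting complex $Y$ has fundamental group $\Gamma$. The angle of the $k$-gons is $\omega:=\pi(1-2/k)$, which lies in $[\pi/2,\pi)$.

\emph{Step 1: the link.} The link of $o$ consists of a round unit sphere $\Sigma_t$ for each torus, together with arcs of length $\omega$. The sphere $\Sigma_t$ contains the \emph{marked points} $x_{l,j,t}^\pm$, any two of which are at spherical distance at least $\pi/2$. For $t<t'$, the arcs between $\Sigma_t$ and $\Sigma_{t'}$ are of two types:
\begin{itemize}
\item[(A)] one arc from $x_{l,j,t}^-$ to $x_{l,j+1,t'}^+$, for each $l$ and each $0\le j\le k-2$;
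\item[(B)] one arc from $x_{l,0,t}^+$ to $x_{l,k-1,t'}^-$ for each $l$, provided that $k-1$ divides $t'-t$.
\end{itemize}
Thus every arc joins two different spheres, and joins a point with superscript $+$ to one with superscript $-$. Moreover, no marked point has two arcs leading to the same sphere.

We check that the link is CAT(1) using (F2). Each of its own vertex links is a round sphere together with some isolated points, and so is CAT(1). Suppose that the link contains an isometrically embedded circle of length less than $2\pi$. This circle cannot lie in a single $\Sigma_t$. It therefore splits into complete arcs and paths within a sphere between distinct marked points. Each piece has length at least $\pi/2$, so there are at most three pieces, and at least two of them are arcs. If exactly two are arcs, then some marked point has two arcs leading to the same sphere. If three are arcs, then the signs cannot alternate. Both cases are impossible. By (F1), the universal cover $\tilde Y$ is CAT(0).

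\emph{Step 2: straight segments are geodesics.} A straight segment in one of the tori is a local geodesic of $Y$. Indeed, away from the edges, $Y$ coincides locally with the torus. Near an interior point of an edge, $Y$ is a Euclidean ball with half-discs attached along a diameter, and it retracts onto the ball without increasing distances. At $o$, two antipodal points of $\Sigma_t$ are at distance $\pi$ in the link, because a path that leaves $\Sigma_t$ and returns to it has length at least $2\omega\ge\pi$.

By (F3), these segments lift to geodesics of $\tilde Y$. In particular, a nonzero element of $\Z^{kL}$ lifts to a path with distinct endpoints. This proves (i).

\emph{Step 3: polygons.} Call a relation $h_1\cdots h_m=1$ \emph{short} if $1\le m\le k$ and the $h_i$ are nontrivial elements of distinct subgroups $\Lambda_{t_i}$. By Step 2, a short relation lifts to a geodesic polygon in $\tilde Y$. Two points on different spheres are at distance at least $\omega$ in the link, with equality only if they are the ends of an arc. So for $m\ge2$ all angles of the polygon are at least $\omega$.

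Take a short relation with $m$ minimal. Then $m\ge2$ because $h_1\ne1$, and $m\ne2$ because geodesics are unique. The vertices are distinct by minimality. Hence $m\omega\le(m-2)\pi$, which means that $m\ge k$. It follows that every short relation has $m=k$, that its polygon has distinct vertices, and that all its angles equal $\omega$.

Now let $g_0,\dots,g_{k-1}$ be as in (ii), and not all trivial. Deleting the trivial factors leaves a short relation, so in fact none of them is trivial. For each $0\le j\le k-2$, the initial directions of $g_j^{-1}$ and $g_{j+1}$ must be the ends of an arc between $\Sigma_{jn}$ and $\Sigma_{(j+1)n}$. There are two possibilities.
\begin{itemize}
\item If the arc has type (A), then $g_j$ and $g_{j+1}$ are positive powers of $x_{l,i,jn}$ and $x_{l,i+1,(j+1)n}$ respectively, for some $l$ and some $i\le k-2$.
\item If it has type (B), then they are negative powers of $x_{l,0,jn}$ and $x_{l,k-1,(j+1)n}$ respectively, for some $l$.
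\end{itemize}
Two consecutive corners share a factor $g_j$. They cannot have different types, because of the sign of the exponent. They cannot both have type (B), because $k-1\ne0$. Hence all $k-1$ corners have type (A). Thus $l$ is constant, and the middle index increases by one at each of $k-1$ steps, so it starts at $0$. This proves (ii).

\emph{Step 4: the shift.} The automorphism $\sigma$ is induced by an isometry of $Y$ fixing $o$. This lifts to an isometry of $\tilde Y$ that fixes a lift $\tilde o$ and sends $g\tilde o$ to $\sigma(g)\tilde o$. Suppose that $\sigma^n(g)=g\ne1$ for some $n\ne0$. Then the $n$th power of the isometry fixes the geodesic from $\tilde o$ to $g\tilde o$, and hence fixes its initial direction. But it sends each $\Sigma_t$ to $\Sigma_{t+n}$, and so preserves no sphere and no arc of the link. This contradiction proves (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{poly}]
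Put $p(n):=(n,n^2)$. Consider the group with generators $x_v,y_v,z_v$ ($v\in\Z^2$) and relations
$$x_v\,y_{v+p(n)}\,z_{v+2p(n)}=1\qquad(v\in\Z^2,\ n\in E).$$
Build its presentation complex out of unit equilateral triangles. The link of the vertex is a disjoint union of three simple bipartite graphs, with edges of length $\pi/3$. These edges join $x_v^-$ to $y_{v+p(n)}^+$, $y_v^-$ to $z_{v+p(n)}^+$, and $z_v^-$ to $x_{v-2p(n)}^+$, for $n\in E$.

A cycle with four edges would give $p(n_1)+p(n_3)=p(n_2)+p(n_4)$ with $n_1\notin\{n_2,n_4\}$. This is impossible, since two numbers are determined up to order by their sum and the sum of their squares. So every cycle has length at least $2\pi$. The universal cover is therefore CAT(0), and its edges are geodesics.

Suppose that $x_0y_{p(n)}z_{2p(n)}=1$. This relation lifts to a geodesic triangle whose angles are positive multiples of $\pi/3$. By (F3) they all equal $\pi/3$. Hence $x_0^-$ is adjacent to $y_{p(n)}^+$, and so $n\in E$. The converse holds by definition.

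It now suffices to take the group von Neumann algebra, the automorphisms $\alpha,\beta$ induced by translating $v$ by $(1,0)$ and $(0,1)$, and the unitaries $x_0,y_0,z_0$.
\end{proof}

\end{document}
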